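\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tP}{\widetilde{\Pi}}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Rounding and formation of corners for capillary water waves}
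\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Keller--Miksis problem has a solution for every angle close to $\pi$. A wedge of ideal fluid, released from rest under surface tension, generates a self-similar solution of the two-dimensional water wave system whose free surface is smooth at all positive times. The corner is converted into an oscillating tail, of which we find the exact decay rate and the asymptotic wave number. Reversing time gives smooth capillary waves of small slope that form a corner in finite time. The proof separates the profile into a non-oscillating part and a part carried by the quasi-homogeneous ray $|\xi|=x^2$, along which the equation reduces to a transport equation.
\end{abstract}

\maketitle

\section{Introduction}

This paper constructs capillary water waves that start from a corner and describes the waves which the corner emits. We know of no earlier rigorous construction of such solutions. We first recall the problem and the linear mechanism that guides the proof, and then state the results.

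\subsection{The Keller--Miksis problem}

Consider an ideal irrotational fluid in a domain $\Omega_t\subset\R^2\simeq\C$, with surface tension $\sigma>0$ and without gravity. Its velocity potential $\Phi$ satisfies
\begin{equation}\label{eq:ww}
\begin{cases}
\Delta\Phi=0 & \text{in }\Omega_t,\\
V_{\mathbf n}=\partial_{\mathbf n}\Phi & \text{on }\partial\Omega_t,\\
\partial_t\Phi+\frac12|\nabla\Phi|^2+\sigma\varkappa=0 & \text{on }\partial\Omega_t.
\end{cases}
\end{equation}
Here $V_{\mathbf n}$ is the normal speed of the surface and $\varkappa$ is its curvature, counted positively where $\Omega_t$ is convex. After a change of the unit of time, we may and do assume that $\sigma=4/9$.

A wedge of fluid at rest has no length scale. Keller and Miksis \cite{KM} therefore looked for its evolution in the form
\begin{equation}\label{eq:ansatz}
\Omega_t=t^{2/3}\Omega,\qquad \Phi(t,z)=\tfrac23\,t^{1/3}\varphi(t^{-2/3}z).
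\end{equation}
This solves \eqref{eq:ww} if and only if $\varphi$ is harmonic in $\Omega$ and
\begin{equation}\label{eq:profile}
(\nabla\varphi-z)\cdot\mathbf n=0,\qquad
\varphi+|\nabla\varphi-z|^2-|z|^2+2\varkappa=0\qquad\text{on }\partial\Omega .
\end{equation}
They computed solutions numerically and found a train of capillary waves on each side of the wedge. Linearized versions of the problem were solved by Lawrie \cite{La}, and the analogous problem for cones was studied numerically by Sierou and Lister \cite{SL}. As far as we know, the existence of a solution of the nonlinear problem has not been proved for any angle other than $\pi$.

A corner lies at the scaling-critical regularity of \eqref{eq:ww}. The Cauchy theories of Alazard, Burq and Zuily \cite{ABZ}, Nguyen \cite{Ng} and Ai \cite{Ai} all require a curvature which is at least locally square integrable, whereas here it is a Dirac mass. Without surface tension, angled crests were treated by Kinsey and Wu \cite{KW}, and Agrawal \cite{Ag1} showed that they are rigid. With surface tension, the estimates of \cite{Ag2} allow a large curvature but not a corner.

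\subsection{Quasi-homogeneous propagation}

For the linearized system, a wave packet of frequency $\xi$ which leaves the origin at time $0$ is found at time $t$ at
\begin{equation}\label{eq:ray}
|x|=\tfrac32\sqrt{\sigma}\,t\,|\xi|^{1/2}=t\,|\xi|^{1/2}.
\end{equation}
Zhu \cite{Zhu} proved that this picture persists for sufficiently regular nonlinear waves. A non-trapped singularity of the data reappears at once as an oscillation at spatial infinity, detected by the quasi-homogeneous scaling $(x,\xi)\mapsto(h^{1/2}x,h\xi)$. In the corresponding weighted spaces, one derivative is worth two powers of $x$.

The theorems of \cite{Zhu} do not apply to a corner, but we use their idea to construct the solution. At time $t=1$, the corner should have been entirely converted into an oscillation on the parabola $|\xi|=x^2$. Away from this parabola the profile equation is elliptic at infinity, and along it the equation is one of transport. We solve the two regimes in different weighted spaces and couple them by a fixed point argument.

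\subsection{Main results}

\subsubsection{Rounding of a corner}

For $|\ep|<1$, the domain $\{y>|x|\tan(\pi\ep/2)\}$ is a wedge of angle $\pi(1-\ep)$. It is convex if $\ep>0$ and reflex if $\ep<0$.

\begin{theorem}\label{thm:main}
There exist $\ep_0,C>0$ such that the following holds for $|\ep|\le\ep_0$. There are an even function $\eta\in C^\infty(\R)$ and a harmonic function $\varphi\in C^\infty(\overline\Omega)$ on $\Omega=\{y>\eta(x)\}$ which solve \eqref{eq:profile}. They satisfy $\nabla\varphi\in L^2(\Omega)$ and
\begin{equation}\label{eq:asym}
\Big|\eta(x)-|x|\tan\frac{\pi\ep}2\Big|\le C|\ep|\jp x^{-1/2},\qquad
\Big|\eta'(x)-\operatorname{sgn}(x)\tan\frac{\pi\ep}2\Big|\le C|\ep|\jp x^{-3/2}.
\end{equation}
\end{theorem}

Thus \eqref{eq:ansatz} is a smooth solution of \eqref{eq:ww} for $t>0$. As $t\to0^+$, its surface converges uniformly to that of the wedge, and in $C^1$ away from the vertex. Its total kinetic energy is a constant multiple of $t^{2/3}$, so the fluid starts from rest.

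\subsubsection{The oscillating tail}

The second estimate in \eqref{eq:asym} is sharp.

\begin{theorem}\label{thm:tail}
If $\ep\ne0$ is small enough, the solution of Theorem~\ref{thm:main} has the following property. There exist $c_\ep>0$ and a $C^1$ function $\Psi$ with $\Psi'(\rho)\sim\rho^2$ such that, with $\rho=|x+i\eta(x)|$,
\[
\arctan\eta'(x)=\frac{\pi\ep}2+c_\ep\,\rho^{-3/2}\sin\Psi(\rho)+o(\rho^{-3/2})\qquad\text{as }x\to+\infty .
\]
\end{theorem}

At time $t$ and at a large distance $\rho$ from the vertex, the wave number is therefore asymptotic to $\rho^2/t^2$, in agreement with \eqref{eq:ray}.

\subsubsection{Formation of a corner}

The known singularities of \cite{CCFGG,CS} for water waves with surface tension are self-intersections of a smooth surface. Time reversal yields a singularity of another kind.

\begin{corollary}\label{cor:blowup}
For every small $\ep\neq0$ and every $T>0$, the system \eqref{eq:ww} has a smooth solution on $[0,T)$ with finite kinetic energy, whose surface is a graph of slope $O(|\ep|)$ and converges uniformly, as $t\to T$, to a corner of angle $\pi(1-\ep)$. In any neighborhood of the vertex, the maximal curvature is at least $c\,(T-t)^{-2/3}$ for some $c>0$ and $t$ close to $T$.
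\end{corollary}

We point out the limits of these results. The angle is close to $\pi$, gravity is absent, and we do not prove uniqueness. Moreover, by Theorem~\ref{thm:tail}, the curvature of the initial surface in Corollary~\ref{cor:blowup} is unbounded at infinity. The corollary is thus a dispersive blow-up in the spirit of Bona and Saut \cite{BS}, and not a blow-up for data in the Sobolev spaces of the Cauchy theory.

Self-similar solutions issued from a corner are known for the binormal flow \cite{GRV}, for a planar flow related to the modified KdV equation \cite{PV} and for the Muskat problem \cite{GGNP}. The first two profiles solve ordinary differential equations, and the third problem is parabolic. Our equation is nonlocal, quasilinear and dispersive. As for the modified KdV profile in \cite{CCV}, the nonlinearity changes the phase of the tail by an unbounded amount. We therefore take the frequency of the tail as an additional unknown. To remove the quadratic and the non-resonant cubic terms, we borrow the substitution that underlies the exact capillary waves of Crapper \cite{Cr}.

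\subsection{Outline of paper}

In \S\ref{sec:spaces}, we collect estimates in weighted spaces. In \S\ref{sec:model}, we write \eqref{eq:profile} in conformal coordinates and solve its linearization. In \S\ref{sec:approx}, we turn linear solutions into approximate nonlinear profiles. In \S\ref{sec:proofs}, we prove the main results.

\section{Weighted spaces and commutators}\label{sec:spaces}

\subsection{Weighted spaces}

Functions depend on $\al\in\R$. We write $D=-i\partial_\al$ and $\cD=-\al\partial_\al-1$, so that $\cD$ acts as $\xi\partial_\xi$ on the Fourier side. The support of $\hat u$ is denoted by $\spec u$.

We call $u$ \emph{holomorphic} if $\spec u\subset[0,\infty)$. Such a function extends to the upper half plane $\Hp$, and the extension has the same supremum if $u$ is bounded. We call $u$ \emph{symmetric} if $u(-\al)=\overline{u(\al)}$. Let $P=\mathbf 1_{(0,\infty)}(D)$. If $u\in L^2$ is real, then $2iPu$ is the holomorphic function in $L^2$ with imaginary part $u$.

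For $p\in\R$ and $N\in\mathbb N$, define $L^2_p$ and $S^N_p$ by the norms
\[
\|u\|_p=\|\jp\al^pu\|_{L^2},\qquad
\|u\|_{S^N_p}=\sum_{j\le N}\|\partial^ju\|_{p+j}\simeq\sum_{j\le N}\big(\|\partial^ju\|_p+\|\cD^ju\|_p\big).
\]

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{enumerate}
\item A Fourier multiplier whose symbol is bounded with all its derivatives is bounded on every $L^2_p$. If $\chi\in C_c^\infty$ equals $1$ near $0$, then $\chi(D)$ maps $S^N_p$ and $L^2_{p+N}$ to $S^N_p$, and $\|(1-\chi(D))u\|_p\lesssim\|\partial^Nu\|_p$.
\item If $u\in S^N_p$, then $|\partial^ju|\lesssim\jp\al^{-p-j-1/2}$ for $j<N$. If $N\ge1$, then $S^N_p\cdot S^N_{p'}\subset S^N_{p+p'+1/2}$.
\item If $|p|<1/2$, then $P$ is bounded on $S^N_p$, and $u\mapsto\int_0^\al u$ maps $S^N_p$ to $S^{N+1}_{p-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier transform maps $L^2_p$ onto $H^p$. This gives (1), where for the last estimate we factor $\xi^N$ out of $1-\chi$. Statement (2) follows from the Sobolev inequality on dyadic intervals. The Hilbert transform is bounded on $L^2_p$ for $|p|<1/2$, see \cite{St}, and it commutes with $\partial$ and $\cD$. Together with Hardy's inequality, this gives (3).
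\end{proof}

The errors will be measured in the sum of Hilbert spaces
\[
\cY=S^3_{-3/4}+L^2_{9/4},
\]
which is a separable Hilbert space. By Lemma~\ref{lem:basic}(1), we have $S^2_{1/2}\subset\cY$.

Fix a smooth real even function $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Fix also a smooth real function $\Pi$, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. We write $\Pi$ for $\Pi(D)$ as well, and set
\[
\tP=\Pi(4D),\qquad I=\tP\,(iD)^{-1}.
\]
These operators are bounded on every $L^2_p$, and $\partial I=I\partial=\tP$. Note that $\tP u=u$ if $\spec u\subset[1/4,\infty)$.

\subsection{Commutators}

The second estimate below expresses the ellipticity of $\partial-iK$ away from the ray $\xi=K(\al)\approx\al^2$.

\begin{lemma}\label{lem:comm}
Let $Q$ be $\Pi$ or $\tP$.
\begin{enumerate}
\item If $|c'|\lesssim\jp\al^{s}$, then $\|[Q,c]u\|_p\lesssim\|u\|_{p+s}$.
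\item Let $0\le\delta\le1/2$. Suppose that $|\partial^jK|\lesssim\jp\al^{1+\delta}$ for $1\le j\le3$ and that $K\gtrsim\jp\al^{2-\delta}$ for $|\al|\ge1$. Then
\[
\|[Q,K]u\|_p\lesssim\|u'-iKu\|_{p-1+2\delta}+\|u\|_{p-3+3\delta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The derivative of the symbol of $Q$ is in $C_c^\infty$. Hence $[Q,c]$ has the kernel
\[
\omega(\al-\beta)\int_0^1c'(\al+\lambda(\beta-\al))\,d\lambda
\]
with $\omega$ a Schwartz function, and (1) follows from Schur's test.

Let $\psi$ be a smooth even function, equal to $0$ for $|\al|\le1$ and to $1$ for $|\al|\ge2$, and put
\begin{equation}\label{eq:k}
k=\psi/(iK).
\end{equation}
Then $|k|\lesssim\jp\al^{-2+\delta}$ and $|k'|+|k''|\lesssim\jp\al^{-3+3\delta}$. With $f=u'-iKu$, we have $u=(1-\psi)u+k(u'-f)$. The kernel $C$ of $[Q,K]$ and its first two derivatives in $\beta$ are $O(\jp\beta^{1+\delta}\jp{\al-\beta}^{-N})$ for all $N$. Integration by parts gives
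\[
Cu=C((1-\psi)u)-C(kf)-C_1u,
\]
where $C_1$ has the kernel $\partial_\beta(C(\al,\beta)k(\beta))$. We apply this identity once more to $C_1$ and conclude by Schur's test.
\end{proof}

\section{The model equation}\label{sec:model}

\subsection{Conformal formulation}

Let $z$ map $\Hp$ conformally onto $\Omega$, and let $q$ be holomorphic with $\Re q=\varphi\circ z$. On the real axis, put
\[
r=\bar zz'-q',\qquad\theta=\arg z'.
\]
Since $\overline{(z-\nabla\varphi)}\,z'=r$ and $\varkappa=\theta'/|z'|$, the equations \eqref{eq:profile} are equivalent to
\begin{equation}\label{eq:conf}
\Im r=0,\qquad E:=|z'|\,(|z|^2-\Re q)-\frac{r^2}{|z'|}-2\theta'=0 .
\end{equation}

Linearize at the flat solution $z=\al$, $q=0$, and write $z=\al+w'$ with $w$ holomorphic. The first equation holds for $q=\al w'-2w$, and then $r=\al+2\Re w'$. The linearization of $E$ is $\Re Lw$, where
\begin{equation}\label{eq:L}
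Lw=2iw'''+2\al^2w''-3\al w'+2w=\big((2\cD+3)(\cD+3)+2D^3\big)w .
\end{equation}
For $\xi>0$, set $t=\frac23\xi^{3/2}$ and $u=\xi^3\hat w$. A direct computation gives
\begin{equation}\label{eq:osc}
\widehat{Lw}=2(\partial_t^2u+u).
\end{equation}

\subsection{Solution of the linearized equation}

Define the holomorphic function
\[
\gamma_0(\al)=\frac32\,\frac{\al+2i}{(\al+i)^2}=\frac3{2\al}+O(\al^{-3}).
\]

\begin{proposition}\label{prop:linear}
To each real even $h\in\cY$ one can assign, linearly, symmetric functions $w_L,w_H$ with $\spec w_L\subset[0,2]$, $\spec w_H\subset[1,\infty)$ and $\Re L(w_L+w_H)=h$, such that the following holds. If
\[
g_\flat=w_H'',\qquad F=g_\flat'-(i\al^2-\gamma_0)g_\flat,
\]
then $\spec F\subset[1,\infty)$ and
\[
\|w_L\|_{S^5_{-3/4}}+\|w_H\|_{H^2}+|g_\flat(0)|+\|F\|_{9/4}+\|Lw_H-2iF\|_3\lesssim\|h\|_\cY .
\]
\end{proposition}

\begin{proof}
Let $h_1=\chi(D)h\in S^3_{-3/4}$ and $h_2=h-h_1\in L^2_{9/4}$. By Lemma~\ref{lem:basic},
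\[
h_+=\Big(h_1(0)+2\int_0^\al Ph_1'\Big)+2Ph_2
\]
is a symmetric holomorphic element of $\cY$ with real part $h$. We shall solve $Lw=h_+$.

Let $\omega$ be a symmetric Schwartz function with $\omega(0)=1$ and $\spec\omega\subset[1,2]$. If we multiply the first term of $h_+$ by $\omega(\lambda\al)$ and let $\lambda\to0^+$, the product converges to this term in $S^3_{-3/4}$. So it suffices to prove the estimates, in terms of $\|h_+\|_\cY$, when $\hat h_+$ is continuous and vanishes near $(-\infty,0]$. In that case, \eqref{eq:osc} and Duhamel's formula give the solution
\[
\hat w(\xi)=\int_0^1M_0(\lambda,\xi)\,\hat h_+(\lambda\xi)\,\lambda^{1/2}d\lambda,\qquad
M_0(\lambda,\xi)=\frac{\sin\big(\frac23(1-\lambda^{3/2})\xi^{3/2}\big)}{2\xi^{3/2}} .
\]
The function $M_0$ is entire in $\xi$. We set $w_L=\chi(D)w$ and $w_H=w-w_L$.

\emph{Low frequencies.} Let $U_\lambda u=\lambda^{-1}u(\cdot/\lambda)$. Consider symbols $M(\lambda,\xi)$ with $\xi$ in a fixed compact set and with all $(\lambda\partial_\lambda)^j\partial_\xi^lM$ bounded, and put
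\[
\cT_Mu=\int_0^1M(\lambda,D)\,U_\lambda u\,\lambda^{1/2}d\lambda .
\]
Since $\|U_\lambda u\|_{-3/4}\le\lambda^{-5/4}\|u\|_{-3/4}$, the operator $\cT_M$ is bounded on $L^2_{-3/4}$. Using $\lambda\partial_\lambda U_\lambda=U_\lambda\cD$, we obtain
\[
\cD\cT_M=\cT_{\xi\partial_\xi M}+\cT_M\cD,\qquad
\cT_M\cD=M(1,D)-\cT_{(\lambda\partial_\lambda+3/2)M}.
\]
Let $\chi_1\in C_c^\infty$ and $M=\chi_1M_0$. As $M(1,\cdot)=0$, the operators $\cD\cT_M$ and $\cD^2\cT_M$ have the form $M'(1,D)+\cT_{M''}$. By the first identity, three more powers of $\cD$ can be moved onto the argument. The derivatives $\partial^j$ only change the symbol. Therefore $\cT_M$ maps $S^3_{-3/4}$ to $S^5_{-3/4}$. Since $\chi_1(D)w=\cT_M\chi(D/R)h_+$ for large $R$, we conclude that
\begin{equation}\label{eq:lowlin}
\|\chi_1(D)w\|_{S^5_{-3/4}}\lesssim\|h_+\|_\cY\qquad\text{for every }\chi_1\in C_c^\infty .
\end{equation}

\emph{High frequencies.} Let $f=Lw_H=(1-\chi(D))h_+-[L,\chi(D)]w$. On the Fourier side, the commutator is a differential operator of order one supported in $1\le\xi\le2$. There $\hat w$ belongs to $H^{17/4}$, by \eqref{eq:lowlin}. So $\|f\|_{9/4}\lesssim\|h_+\|_\cY$.

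The function $u=\xi^3\hat w_H$ vanishes for $\xi\le1$. By \eqref{eq:osc}, $u-\hat f/2$ solves the oscillator equation with source $-\partial_t^2\hat f/2$ and zero data. Hence, for $\xi\ge1$,
\[
|u(\xi)|\lesssim\|\hat f\|_{L^\infty}+\int_1^\xi\big|(s^{-1/2}\hat f'(s))'\big|\,ds\lesssim(1+\log\xi)^{1/2}\|f\|_2 .
\]
It follows that $w_H\in H^2$.

Put $v=w_H'$. Applying $I$ once and twice to $Lw_H=f$ gives
\begin{align}
2\al^2v+2ig_\flat&=7\al w_H-9Iw_H+If,\label{eq:I1}\\
2\al^2w_H+2iv&=11\al Iw_H-20I^2w_H+I^2f.\label{eq:I2}
\end{align}
Two uses of \eqref{eq:I2} give $w_H\in L^2_2$. Then \eqref{eq:I1} gives $v\in L^2_2$, and two more uses of \eqref{eq:I2} give $w_H\in L^2_4$. Returning to \eqref{eq:I1}, we get $\al^2v+ig_\flat\in L^2_{9/4}$. Therefore
\[
2iF-Lw_H=3\al v+2i\gamma_0g_\flat-2w_H\in L^2_3,
\]
and $F\in L^2_{9/4}$. Each of these inclusions comes with a bound by $\|h_+\|_\cY$. Finally, the definition of $F$ bounds $g_\flat$ in $H^1(-1,1)$, and hence bounds $g_\flat(0)$.
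\end{proof}

\section{Approximate profiles}\label{sec:approx}

\subsection{Parameters}

Let $\ep\ne0$, and set
\[
\nu=1-\ep,\quad m=(1-i\al)^{-\ep},\quad b=|m|=\jp\al^{-\ep},\quad\gamma=\nu\gamma_0,\quad K_0=\nu b^3\al^2 .
\]
Let $\cK$ be the set of real even $K\in W^{3,\infty}_{\mathrm{loc}}$ such that
\[
|\partial^j(K-K_0)|\le|\ep|^{1/2}\jp\al,\qquad0\le j\le3 .
\]

Fix $M>0$. Throughout this section, $h\in\cY$ is real and even with $\|h\|_\cY\le M|\ep|$, and $K\in\cK$. The functions $w_L,w_H,g_\flat,F$ are those of Proposition~\ref{prop:linear}, and $k$ is given by \eqref{eq:k}. Constants may depend on $M$ but not on $(\ep,h,K)$, and $|\ep|$ is small depending on $M$.

We write $u=\cO_a$ if, for every $\delta>0$, we have $\|u\|_{a-1/2-\delta}\lesssim_\delta|\ep|$ once $|\ep|$ is small enough. We write $u=\cO_a^\infty$ if, in the same sense, $|u|\lesssim_\delta|\ep|\jp\al^{-a+\delta}$. Both mean that $u$ has size $\ep\jp\al^{-a}$, up to an arbitrarily small loss in the exponent. In particular, powers of $b$ do not affect these relations, and $F=\cO_{11/4}$. We have $\cO^\infty_a\subset\cO_a$ and $\cO_a^\infty\cO_{a'}\subset\cO_{a+a'}$. By the Sobolev inequality,
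\begin{equation}\label{eq:sob}
u=\cO_a,\quad u'=\cO_{a'},\quad a'\le a+1\quad\Longrightarrow\quad u=\cO^\infty_{(a+a'-1)/2}.
\end{equation}

From $(h,K)$ we now build holomorphic functions $z$ and $q$. It will be clear from the formulas that $g$ (defined next), $iz$ and $q$ are symmetric, and that $E$ and its parts are even.

\subsection{The oscillating part}

Solve the transport equation
\[
\tilde g'=(iK-\gamma)\tilde g+b^3F,\qquad\tilde g(0)=g_\flat(0),
\]
and set $g=\Pi\tilde g$. Then $\spec g\subset[1/2,\infty)$.

\begin{lemma}\label{lem:g}
We have
\begin{equation}\label{eq:g}
g'=(iK-\gamma)g+b^3F+\cO_{7/2}.
\end{equation}
Moreover, $|g|\lesssim|\ep|\jp\al^{-3\nu/2}$, and there is $\mathfrak a\in\C$ such that
\begin{equation}\label{eq:amp}
\big|\al^{3\nu/2}e^{-i\int_0^\al K}g(\al)-\mathfrak a\big|\lesssim|\ep|\,\al^{-1/8}\qquad(\al\ge1).
\end{equation}
In particular, $g=\cO^\infty_{3/2}$ and $g'-iKg=\cO_{5/2}$.
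\end{lemma}

\begin{proof}
Let $G=\exp\int_0^\al(iK-\gamma)$. Since $K$ is real, $|G|\simeq\jp\al^{-3\nu/2}$. Also, $\al^{3\nu/2}e^{-i\int_0^\al K}G$ has a limit at $+\infty$, attained at the rate $1/\al$. Suppose that $u'=(iK-\gamma)u+f$ with $|u(0)|+\|f\|_{11/5}\lesssim|\ep|$. Then $(u/G)'=f/G$, and the Cauchy--Schwarz inequality gives
\[
\int_{|\beta|\ge|\al|}|f/G|\,d\beta\lesssim|\ep|\jp\al^{-1/8}.
\]
So $u$ obeys the pointwise bound of the lemma and an estimate of the form \eqref{eq:amp}.

This applies to $\tilde g$, whence $\tilde g=\cO_{3/2}$ and $\tilde g'-iK\tilde g=\cO_{5/2}$. Since $\Pi F=F$,
\[
g'-(iK-\gamma)g-b^3F=i[\Pi,K]\tilde g-[\Pi,\gamma]\tilde g+[\Pi,b^3]F .
\]
By Lemma~\ref{lem:comm}, each term on the right is $\cO_{7/2}$. This proves \eqref{eq:g}, which bounds $g$ in $H^1(-1,1)$. The first paragraph now applies to $g$.
\end{proof}

\subsection{The conformal map and the potential}

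With $\zeta=w_L'\in S^4_{1/4}$, define
\[
z_L=m\,(\al+i\ep+\zeta).
\]
Since $m'/m=-\ep/(\al+i)$, we find that
\begin{equation}\label{eq:zL}
z_L'=m(\nu+x_1),\qquad\bar z_Lz_L'=b^2(\nu\al+x_2),
\end{equation}
where
\[
x_1=\zeta'+\ep\,\frac{i\nu-\zeta}{\al+i},\qquad
x_2=(\al-i\ep+\bar\zeta)\zeta'+\nu\bar\zeta-\ep\zeta+\ep\,\frac{(i\nu-\zeta)(\bar\zeta-i-i\ep)}{\al+i}.
\]
Thus $x_1$ is $O(\ep)$ in $S^3_{3/8}$, and $x_2$ is $O(\ep)$ in $S^3_{1/4}$. Next, set
\[
U=g+\frac{g^3}{48},\qquad z_H=I\big(z_L'(e^U-1)\big),\qquad z=z_L+z_H .
\]
The function $z_L'(e^U-1)$ has its spectrum in $[1/2,\infty)$. Hence so does $z_H$, and
\begin{equation}\label{eq:zprime}
z'=z_L'e^U .
\end{equation}
The polynomial $U$ is the cubic Taylor polynomial of $4\operatorname{artanh}(g/4)$, which is Crapper's substitution.

\begin{lemma}\label{lem:zH}
We have $z_H=z_L'kg+\cO_{9/2}$. Moreover, $z_H=\cO_{7/2}$, $z_H=\cO^\infty_2$, $z_H'=\cO^\infty_{3/2}$ and $z_H''=\cO_{-1/2}$.
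\end{lemma}

\begin{proof}
Let $v=z_L'k(g+g^2/4)$. We have $|(z_L'k)'|\lesssim\jp\al^{-3+\delta}$ and $g'-iKg=\cO_{5/2}$. Therefore
\[
v'=\psi z_L'(g+g^2/2)+\cO_{9/2}=z_L'(e^U-1)+\cO_{9/2},
\]
and $z_H=\tP v+\cO_{9/2}$. By Lemma~\ref{lem:comm}(1),
\[
v-\tP v=[z_L'k,\tP](g+g^2/4)=\cO_{9/2}.
\]
As $z_L'kg^2=\cO_5$, the first claim follows. The others follow from it, \eqref{eq:zprime}, Lemma~\ref{lem:g} and \eqref{eq:sob}.
\end{proof}

We now solve the first equation of \eqref{eq:conf} exactly. Put
\[
J=\bar z_Lz_H'-\bar z_L'z_H,\qquad
\varrho=\Im\big((1-\tP)J+\bar z_Hz_H'\big),\qquad
n=\big(1-\Pi(4D)-\Pi(-4D)\big)\varrho,
\]
and $q=q_L+q_H$, where
\[
q_L=-2w_L(0)+2i\int_0^\al P\big(\Im(\bar z_Lz_L')+n\big),\qquad q_H=I(J+2i\varrho).
\]
The function $n$ is real, and $Pn+\tP\varrho=P\varrho$. Hence
\[
\Im q'=\Im(\bar z_Lz_L')+\Im\tP J+\varrho=\Im(\bar zz'),
\]
so $r$ is real. Write $r=r_L+r_H$ and $|z|^2-\Re q=a_L+a_H$, with
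\[
r_L=\Re(\bar z_Lz_L'-q_L'),\qquad a_L=|z_L|^2-\Re q_L .
\]

\begin{lemma}\label{lem:q}
We have $\|n\|_{S^3_{1/2}}\lesssim\ep^2$, $q_H=\cO_{5/2}$ and $q_H'=\cO_{1/2}$. Moreover,
\[
a_H=\Re(\bar z_Lz_H)+\cO_{7/2},\qquad r_H=2\Re(\bar z_L'z_H)+\cO_{9/2},\qquad r_H^2=\cO_{7/2}.
\]
\end{lemma}

\begin{proof}
Let $y=(1-\chi(8D))\bar z_L$. By \eqref{eq:zL}, $\partial^4z_L=\cO_3$, so $y$ and $y'$ are $\cO_3$ by Lemma~\ref{lem:basic}(1). The spectrum of $\bar z_L-y$ lies in $[-1/4,1/4]$, and that of $z_H$ lies in $[1/2,\infty)$. Therefore
\[
(1-\tP)J=(1-\tP)(yz_H'-y'z_H),\qquad(1-\tP)(\bar z_Lz_H)=(1-\tP)(yz_H).
\]
Both expressions are $\cO_{9/2}$, and so is $\bar z_Hz_H'$. Since all three are quadratic in quantities of size $\ep$, we even have $\varrho/\ep=\cO_{9/2}$. The bound for $n$ follows from Lemma~\ref{lem:basic}(1).

From $J=(\bar z_Lz_H)'-2\bar z_L'z_H$ we get
\[
q_H=\bar z_Lz_H+\cO_{7/2},\qquad q_H'=J+\cO_{9/2}.
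\]
This bounds $q_H$ and $q_H'$. Inserting it in
\[
a_H=2\Re(\bar z_Lz_H)+|z_H|^2-\Re q_H,\qquad
r_H=\Re(\bar z_Lz_H'+\bar z_Hz_L'+\bar z_Hz_H'-q_H')
\]
gives the two expansions. In particular, $r_H=\cO_{7/2}$. Differentiating the last formula and using $z_H''=\cO_{-1/2}$, we get $r_H'=\cO_{-3/2}$. By \eqref{eq:sob}, $r_H=\cO^\infty_{1/2}$, and the last claim follows.
\end{proof}

\subsection{Decomposition of the error}

Set
\[
\tau=\Re U,\quad\theta_L=\arg z_L',\quad A=|z_L'|a_L,\quad B=\frac{r_L^2}{|z_L'|},\quad\Lambda=\frac{A+B}2 .
\]
By \eqref{eq:zprime}, we have $|z'|=|z_L'|e^\tau$ and $\theta=\theta_L+\Im U$. Thus
\begin{equation}\label{eq:E}
E=e_L\cosh\tau+e_H,
\end{equation}
where $e_L=A-B-2\theta_L'$ and
\begin{equation}\label{eq:eH}
e_H=2\Lambda\sinh\tau-2\Im U'+2\theta_L'(\cosh\tau-1)+e^\tau|z_L'|a_H-e^{-\tau}\,\frac{2r_Lr_H+r_H^2}{|z_L'|}.
\end{equation}

\subsubsection{The non-oscillating error}

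\begin{lemma}\label{lem:low}
There is a real even $e_0\in\cY$, independent of $(M,\ep,h,K)$, such that
\[
\|b^{-3}e_L-\ep e_0-\Re Lw_L\|_\cY\lesssim\ep^2 .
\]
Moreover,
\[
|z_L'|=b(\nu+y_1),\qquad r_L=b^2(\nu\al+y_2),\qquad\Lambda=K_0+b^3y_3,
\]
where $y_1$, $y_2$, $y_3$, $\theta_L'$ are $O(\ep)$ in $S^3_{5/4}$, $S^3_{1/4}$, $S^3_{-3/4}$, $S^2_{11/8}$ respectively.
\end{lemma}

\begin{proof}
Regard $\ep$, $w_L\in S^5_{-3/4}$ and the real function $n\in S^3_{1/2}$ as independent variables near the origin. Say that an expression is \emph{regular in} a space if it is a smooth map of these variables into that space and vanishes at the origin.

By Lemma~\ref{lem:basic}(2), $x_1$ is regular in $S^3_{3/8}$ and $x_2$ is regular in $S^3_{1/4}$. Both $|x_1|^2$ and
\[
\Re x_1=\Re\zeta'+\ep\nu\jp\al^{-2}-\ep\Re\frac\zeta{\al+i}
\]
are regular in $S^3_{5/4}$. Hence so is $y_1=|\nu+x_1|-\nu$. Also,
\[
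\theta_L'=\ep\jp\al^{-2}+\Im\frac{x_1'}{\nu+x_1}
\]
is regular in $S^2_{11/8}$.

Now let $\ep$ be complex with $|\ep|<1/16$, and $b=\jp\al^{-\ep}$. By Lemma~\ref{lem:basic}(3), the operators
\[
b^{-2}Pb^2:S^3_{1/4}\to S^3_{1/4},\qquad b^{-2}\Big(\int_0^\al\Big)b^2:S^3_{1/4}\to S^3_{-3/4}
\]
are uniformly bounded. So are the multiplications $b^{-2}:S^3_{1/2}\to S^3_{1/4}$ and $b^{-3}:S^2_{11/8}\to S^2_{1/2}$, and the element $b^{-2}$ of $S^3_{-3/4}$. All of them are weakly holomorphic in $\ep$, hence holomorphic in norm.

It follows that $y_2$ is regular in $S^3_{1/4}$ and that $y_4=b^{-2}a_L-\al^2$ is regular in $S^3_{-3/4}$. Since
\[
b^{-3}A=(\nu+y_1)(\al^2+y_4),\qquad b^{-3}B=\frac{(\nu\al+y_2)^2}{\nu+y_1},
\]
both $b^{-3}A-\nu\al^2$ and $b^{-3}B-\nu\al^2$ are regular in $S^3_{-3/4}$. So $y_3$ is regular in $S^3_{-3/4}$, and $b^{-3}e_L$ is regular in $\cY$.

Let $e_0$ be the derivative of $b^{-3}e_L$ with respect to $\ep$ at the origin. In the direction of a holomorphic $w_L$, the derivative of $q_L$ is $\al w_L'-2w_L$. By \eqref{eq:L}, that of $b^{-3}e_L$ is then $\Re Lw_L$. We conclude by Taylor's formula, since $w_L=O(\ep)$ and $n=O(\ep^2)$.
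\end{proof}

\subsubsection{The oscillating error}

The frequency that the tail ought to have is $\Lambda(1+|g|^2/8)$. Accordingly, we define
\[
K^\sharp=K_0+\chi(D)\big(\Lambda(1+|g|^2/8)-K_0\big),\qquad e_H^*=e_H-2(K^\sharp-K)\Re g .
\]

\begin{lemma}\label{lem:high}
We have $K^\sharp\in\cK$ and
\begin{equation}\label{eq:eHstar}
e_H^*=-2b^3\Im F+\cO_{7/2}.
\end{equation}
Moreover, for some $c>0$,
\begin{equation}\label{eq:eHlin}
\Big\|\frac{e_H^*}{b^3\cosh\tau}-\Re Lw_H\Big\|_{9/4}\lesssim|\ep|^{1+c}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{The frequency.} By Lemmas~\ref{lem:g} and~\ref{lem:low}, $|b^3y_3|+|\Lambda||g|^2\lesssim|\ep|\jp\al^{1/2}$. So all derivatives of $K^\sharp-K_0$ obey this bound, and $K^\sharp\in\cK$ for small $\ep$. Since $K$ is real, $(|g|^2)'=2\Re(\bar g(g'-iKg))=\cO_4$, whence $(\Lambda|g|^2)'=\cO_2$. Also $\partial^3(b^3y_3)=\cO_{11/4}$. Lemma~\ref{lem:basic}(1) now gives
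\begin{equation}\label{eq:Ksharp}
\Lambda(1+|g|^2/8)-K^\sharp=\cO_2 .
\end{equation}

\emph{The principal terms.} From $4(\Re g)^3=\Re g^3+3|g|^2\Re g$ and from \eqref{eq:g}, we obtain
\begin{align*}
\sinh\tau&=\Re\big(g(1+|g|^2/8)+g^3/16\big)+O(|g|^5),\\
\Im U'&=K\Re(g+g^3/16)-\Im(\gamma g)+b^3\Im F+\cO_{7/2}.
\end{align*}
The third harmonics match. As $|\Lambda-K|\lesssim\jp\al$, we have $(\Lambda-K)g^3=\cO_{7/2}$. With \eqref{eq:Ksharp}, this yields
\begin{equation}\label{eq:principal}
2\Lambda\sinh\tau-2\Im U'=2(K^\sharp-K)\Re g+2\Im(\gamma g)-2b^3\Im F+\cO_{7/2}.
\end{equation}

\emph{The subprincipal terms.} The third term of \eqref{eq:eH} is $\cO_{7/2}$. By Lemmas~\ref{lem:zH} and~\ref{lem:q}, the last two terms add up to
\[
|z_L'|\Re(\bar z_Lz_L'kg)-4r_L|z_L'|\Re(kg)+\cO_{7/2}.
\]
For $|\al|\ge2$, up to relative errors $O(|\al|^{-1+\delta})$, we have
\[
|z_L'|=\nu b,\qquad\bar z_Lz_L'=r_L=\nu b^2\al,\qquad k=\frac{-i}{\nu b^3\al^2}.
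\]
In that region, the sum is therefore $(\nu-4\nu)\al^{-1}\Im g+\cO_{7/2}$. So it equals $-2\Im(\gamma g)+\cO_{7/2}$ on $\R$. Adding this to \eqref{eq:principal} proves \eqref{eq:eHstar}.

\emph{Comparison with the model equation.} Write $u\approx\tilde u$ if $\|u-\tilde u\|_{-N}\lesssim|\ep|^{3/2}$ for some fixed $N$. The functions
\[
K-\al^2,\quad K^\sharp-\al^2,\quad\Lambda-\al^2,\quad\gamma-\gamma_0,\quad b^3-1,\quad z_L-\al,\quad z_L'-1,\quad r_L-\al
\]
are all $O(|\ep|^{1/2}\jp\al^3)$. The difference $d=\tilde g-g_\flat$ vanishes at $0$ and solves
\[
d'=(iK-\gamma)d+\big(i(K-\al^2)-(\gamma-\gamma_0)\big)g_\flat+(b^3-1)F .
\]
Hence $d\approx0$ and $d'\approx0$. Since $\Pi g_\flat=g_\flat$, it follows that
\begin{equation}\label{eq:close}
g\approx g_\flat,\qquad g'\approx g_\flat' .
\end{equation}
With $v=w_H'$, the definitions now give successively
\[
z_H\approx v,\quad J\approx\al g_\flat-v,\quad q_H\approx\al v-2w_H,\quad a_H\approx\Re(\al v+2w_H),\quad r_H\approx2\Re v .
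\]
All terms of higher degree in $(g,r_H)$ are $\approx0$. Thus
\[
\frac{e_H^*}{b^3\cosh\tau}\approx\Re\big(2\al^2g_\flat+2ig_\flat'-3\al v+2w_H\big)=\Re Lw_H .
\]
On the other hand, by \eqref{eq:eHstar} and Proposition~\ref{prop:linear}, both sides equal $-2\Im F$ up to $O(\ep)$ in $L^2_{11/4}$. Interpolation between the weights $-N$ and $11/4$ gives \eqref{eq:eHlin}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The fixed point}

Define
\[
\cR(h,K)=b^{-3}\Big(e_L+\frac{e_H^*}{\cosh\tau}\Big).
\]
By Proposition~\ref{prop:linear} and Lemmas~\ref{lem:low} and~\ref{lem:high},
\begin{equation}\label{eq:R}
\|\cR(h,K)-h-\ep e_0\|_\cY=o(|\ep|),
\end{equation}
uniformly in $(h,K)$. Choose $M=\|e_0\|_\cY+1$, and let $\mathcal B$ be the set of real even $h$ with $\|h\|_\cY\le M|\ep|$. For small $\ep$, the map
\[
T(h,K)=\big(h-\cR(h,K),\,K^\sharp\big)
\]
sends $\mathcal B\times\cK$ to itself. Give $\mathcal B$ the weak topology and $\cK$ the topology of locally uniform convergence. The product is then convex, compact and metrizable.

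The map $T$ is continuous. Indeed, let $(h_j,K_j)\to(h,K)$. The corresponding $w_L$, $F$ and $g_\flat(0)$ converge weakly, by linearity. By Duhamel's formula and the bound in $H^1_{\mathrm{loc}}$, the functions $\tilde g$ converge locally uniformly. Each later step of \S\ref{sec:approx} is of one of two kinds:
\begin{itemize}
\item a bounded linear operator applied to a sequence which is bounded in a weighted $L^2$ space;
\item a pointwise smooth function of sequences which are bounded in $H^1_{\mathrm{loc}}$, possibly multiplied by $g'$.
\end{itemize}
The first kind preserves weak convergence. So does the second, because the embedding $H^1_{\mathrm{loc}}\subset C^0_{\mathrm{loc}}$ is compact. Hence $\cR(h_j,K_j)\to\cR(h,K)$ in distributions, and therefore weakly in $\cY$. Likewise $K_j^\sharp\to K^\sharp$ locally uniformly.

By the Schauder--Tychonoff theorem, $T$ has a fixed point. There $K^\sharp=K$, so $e_H^*=e_H$, and $\cR=0$. By \eqref{eq:E}, we get $E=0$. Thus $(z,q)$ solves \eqref{eq:conf}.

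\subsection{Proof of Theorem~\ref{thm:main}}

For $\ep=0$ we take the flat solution. Otherwise, let $(z,q)$ be given by the fixed point.

\subsubsection{Smoothness}

The functions $z'$, $\log z'$ and $q'$ are holomorphic. A holomorphic function belongs to $H^s_{\mathrm{loc}}$ as soon as its imaginary part does, because the Hilbert transform is pseudolocal. We know that $z'\in H^1_{\mathrm{loc}}$. Suppose that $z'\in H^s_{\mathrm{loc}}$ with $s\ge1$. The first equation of \eqref{eq:conf} gives $q'\in H^s_{\mathrm{loc}}$, and the second gives $\theta\in H^{s+1}_{\mathrm{loc}}$. So $z'\in H^{s+1}_{\mathrm{loc}}$. Hence $z$ and $q$ are smooth on $\overline\Hp$.

\subsubsection{The domain}

In $z'=m(\nu+x_1)e^U$, the functions $x_1$ and $U$ are holomorphic and $O(\ep)$ in $L^\infty$. So $z'\ne0$ and $|\arg z'|\lesssim|\ep|$ on $\overline\Hp$. As $\Re z'>0$ on a convex set, $z$ is injective. It is also proper, since $\zeta$ and $z_H$ are bounded. Therefore $z$ maps $\Hp$ conformally onto the domain $\Omega$ above a smooth graph $y=\eta(x)$, and $\eta$ is even by symmetry. We set $\varphi=\Re q\circ z^{-1}$. Then \eqref{eq:profile} holds.

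For $\al\ge1$, we have $m=e^{i\pi\ep/2}\al^{-\ep}\big(1-i\ep/\al+O(\ep\al^{-2})\big)$. Combine this with \eqref{eq:zL}, the bound $|\zeta|+\jp\al|\zeta'|\lesssim|\ep|\jp\al^{-3/4}$ and Lemma~\ref{lem:zH}. We get, for $\al\ge0$,
\begin{equation}\label{eq:far}
z=e^{i\pi\ep/2}\al^\nu+O(\ep\jp\al^{-2/3}),\qquad\theta_L=\frac{\pi\ep}2+O(\ep\jp\al^{-7/4}).
\end{equation}
Since $\jp x\simeq\jp\al^\nu$ and $|U|\lesssim|\ep|\jp\al^{-3\nu/2}$, the estimates \eqref{eq:asym} follow.

\subsubsection{Finite kinetic energy}

We have $\int_\Omega|\nabla\varphi|^2=\int_\Hp|q'|^2$. The contribution of $q_H$ is a constant multiple of $\int\xi|\hat q_H|^2d\xi$. This is at most $C\|q_H\|_1\|q_H'\|_{-1}$, which is finite by Lemma~\ref{lem:q}.

As $q_L'\in L^2$ is holomorphic, it remains to show that $\phi=\Re q_L$ belongs to $H^{1/2}$. We know that $b^{-2}\phi\in S^3_{-3/4}$ and $b^{-2}\phi'\in S^3_{1/4}$. From $r_L=\Re(\bar z_Lz_L')-\phi'$, we obtain the identity
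\[
2\Re(\bar z_Lz_L')\,\phi'-|z_L'|^2\phi=|z_L'|(A-B)-\big(\Im(\bar z_Lz_L')\big)^2+(\phi')^2 .
\]
At the fixed point, $A-B=2\theta_L'-e_H/\cosh\tau\in L^2_1$. By \eqref{eq:zL} and Lemma~\ref{lem:low}, we deduce that
\[
f:=2\al\phi'-\nu\phi\in L^2 .
\]
Hence, for $\al\ge1$ and some constant $c$,
\[
\phi=c\,\al^{\nu/2}-\frac12\al^{\nu/2}\int_\al^\infty\beta^{-1-\nu/2}f(\beta)\,d\beta .
\]
The last term is in $L^2(1,\infty)$ by Hardy's inequality. Since $\phi=O(\al^{1/3})$, we must have $c=0$. As $\phi$ is even, it belongs to $H^1$. This proves Theorem~\ref{thm:main}.\qed

\subsection{Proof of Theorem~\ref{thm:tail}}

Let $\mathfrak a_\ep$ be the constant in \eqref{eq:amp} at the fixed point. By \eqref{eq:amp} and \eqref{eq:far},
\[
\theta=\frac{\pi\ep}2+|\mathfrak a_\ep|\,\al^{-3\nu/2}\sin\Big(\int_0^\al K+\arg\mathfrak a_\ep\Big)+o(\al^{-3\nu/2}).
\]
For large $\al$, the function $\rho=|z(\al)|$ is increasing, with $\rho\sim\al^\nu$ and $d\rho/d\al\sim\nu\al^{\nu-1}$. Since $K\sim\nu\al^{3\nu-1}$, the derivative of the phase with respect to $\rho$ is asymptotic to $\rho^2$. It remains to prove that $\mathfrak a_\ep\ne0$ for small $\ep$.

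By \eqref{eq:R}, $h/\ep\to-e_0$ in $\cY$ as $\ep\to0$. Let $w^0=w_L^0+w_H^0$ be given by Proposition~\ref{prop:linear} for the datum $-e_0$, and let $g^0=(w_H^0)''$. By \eqref{eq:close}, $g/\ep\to g^0$ locally uniformly. Suppose that $\mathfrak a_\ep=0$ along a sequence $\ep\to0$. Passing to the limit in \eqref{eq:amp}, we get $|g^0|\lesssim\jp\al^{-13/8}$. Consequently,
\begin{equation}\label{eq:H1}
\widehat{g^0}\in H^1(\R).
\end{equation}

We now compute $e_0$. For $w_L=0$, the derivative of $z_L$ with respect to $\ep$ at $\ep=0$ is
\[
Z=i-\al\log(1-i\al).
\]
We have $\al Z'-Z=-\al+(\al+i)^{-1}$. So the corresponding derivative of $q_L'$ is $(\al+i)^{-1}=\al Z'-Z+\al$. Let $W_0$ be a primitive of $Z$. The computation leading to \eqref{eq:L} then shows that $e_0-\Re LW_0$ is a polynomial.

Hence $W=W_0+w^0$ is holomorphic and $\Re LW$ is a polynomial. So $\widehat{LW}$ vanishes for $\xi>0$, and \eqref{eq:osc} gives
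\[
\widehat W(\xi)=\xi^{-3}\Big(c_1\cos\big(\tfrac23\xi^{3/2}\big)+c_2\sin\big(\tfrac23\xi^{3/2}\big)\Big),\qquad\xi>0 .
\]
If $c_1=c_2=0$, then $W$ is a polynomial. This is impossible, because $W'-Z$ is bounded while $Z\sim-\al\log|\al|$. For $\xi>2$, we have $\widehat{g^0}=-\xi^2(\widehat W-\widehat{W_0})$, where $\widehat{W_0}$ and its derivative decay exponentially. So the derivative of $\widehat{g^0}$ oscillates with an amplitude comparable to $\xi^{-1/2}$, and it is not square integrable. This contradicts \eqref{eq:H1}.\qed

\subsection{Proof of Corollary~\ref{cor:blowup}}

If $(\Omega_t,\Phi)$ is the solution \eqref{eq:ansatz} given by Theorem~\ref{thm:main}, then $(\Omega_{T-t},-\Phi(T-t,\cdot))$ solves \eqref{eq:ww} for $t<T$. Its surface is the graph of $s\,\eta(x/s)$ with $s=(T-t)^{2/3}$. The bound on the slope and the convergence follow from \eqref{eq:asym}. Since $\ep\ne0$, the profile is not a line, so its curvature $\varkappa$ is nonzero at some point $z_0$. At time $t$, the curvature at the point $sz_0$ is $\varkappa(z_0)/s$.\qed

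\end{document}
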